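\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\F{\mathbf F}\def\E{\mathcal E}\def\A{\mathcal A}\def\G{\mathcal G}
\def\s{\mathfrak s}\def\m{\mathfrak m}
\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\Sel}{Sel}

\title{Cycles on unitary shtukas and the order of vanishing of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
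We prove a theorem of Birch and Swinnerton-Dyer type, in every analytic rank, for Chow groups of stacks of shtukas. The group is an anisotropic unitary group in $n$ variables for the quadratic constant extension of a function field. The $L$-function is the standard one, twisted by a tame character ramified at all bad places. Suppose it vanishes to order $\rho$ at the center. A certain part of the Chow group of $r$-legged shtukas plays the role of the $r$th exterior power of a Mordell--Weil group. We show that it is zero for $r>\rho$, and is isomorphic to the corresponding space of automorphic forms for $r=\rho$. With one leg we obtain cases of the Beilinson--Bloch conjecture in analytic rank one and arbitrarily large codimension, including finite-dimensionality of the isotypic Chow group and bijectivity of the Abel--Jacobi map.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be the function field of a smooth projective geometrically connected curve $X/\F_q$ of genus $g$. This article shows how to read off the central order of vanishing of certain $L$-functions over $K$ from algebraic cycles modulo rational equivalence.

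\subsection{Higher dimension, higher rank}

Modularity and Heegner points explain a simple central zero of the $L$-function of an elliptic curve. There are two directions in which one wants to go further.
\begin{enumerate}
\item (Higher dimension) The Beilinson--Bloch conjecture replaces the Mordell--Weil group with a Chow group. For unitary Shimura varieties, Li--Liu \cite{LL} deduce from a simple zero that the Chow group is nonzero, and Liu--Tian--Xiao--Zhang--Zhu \cite{LTXZZ} bound Selmer groups. These results give no upper bound for the Chow group, because the kernel of the Abel--Jacobi map is not controlled.
\item (Higher rank) Yun--Zhang \cite[\S1.3]{YZ2} propose that a zero of order $r$ is explained by a cycle on a stack of $r$-legged shtukas, whose class spans the determinant of the Selmer group. Liu--Wang \cite{LiW} extend the higher derivative formula behind this proposal to Rankin--Selberg $L$-functions. The plectic conjectures \cite{NS,FG} make similar predictions over number fields.
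\end{enumerate}
Our starting point is the article of Logan--Weinstein \cite{LW}. Their ``higher modularity'' would carry the cycles of Yun--Zhang to powers of an elliptic surface, and so make the determinant of its Selmer group algebraic. We stay on the stack of shtukas, allow any rank $n$, and compute the whole piece of the Chow group in which this determinant should lie.

\subsection{Stacks of unitary shtukas, and the main theorem}

Put $K'=K\F_{q^2}$, $k=\overline\F_q$ and $\Lambda=\overline{\mathbf Q}_\ell\cong\mathbf C$, with $\ell\nmid q$. Stacks are over $k$ unless we say otherwise. Fix $n\ge1$ and the following data.
\begin{itemize}
\item A divisor $m$ of $q+1$ and a function $f\in K^\times$. Let $R\subset X(k)$ be the set where $m\nmid\ord f$, and let $U=X\smallsetminus R$. The cover $y^m=f$ and a faithful character of $\mu_m$ define a rank one local system $\chi$ on $U_{\F_{q^2}}$. It satisfies $\Fr^*\chi\cong\chi^{-1}$.
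\item A Frobenius-stable subset $\Sigma\subset R$, and a subset $\Sigma_\infty\subset\Sigma$ meeting each Frobenius orbit at most once. We assume that $\Sigma_\infty$ contains a point of even degree over $\F_q$.
\item A line bundle $\mathcal L$ on $X_k$.
\end{itemize}
Let $\mathcal X\to X$ be the $n$th root stack along $\Sigma$. Let $B$ classify rank $n$ bundles on $\mathcal X$ whose fiber at each point of $\Sigma$ is the regular representation of $\mu_n$. These are bundles on $X$ with Iwahori structure along $\Sigma$. Define $\Phi\colon B\to B$ by
\[ \Phi(\E)=\Fr^*\E^\vee\otimes\mathcal L(\tfrac1n\Sigma_\infty), \]
where Frobenius acts on the test scheme. The stack $\Sht^r\to U^r$ classifies chains
\[ \E_0\subset\E_1\subset\dots\subset\E_r\cong\Phi(\E_0) \]
in which $\E_i/\E_{i-1}$ has length one and is supported at the leg $x_i\in U$. It is a smooth Deligne--Mumford stack of finite type and dimension $nr$ (Lemma \ref{finite}), empty unless $r$ has a certain parity. These are the unitary shtukas of \cite{FYZ} for $K'/K$, with archimedean places as in \cite{YZ2,LW}. For $n=2$, passing to the adjoint group gives $\mathrm{PGL}_2$-shtukas of the kind considered there.

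We are interested in cycles of middle dimension with coefficients in $\chi$. To make sense of this when $nr$ is odd, fix an elliptic curve $E_0/\F_{q^2}$ with Frobenius $-q$. With coefficients in $\Lambda$ we have $h^1(E_0)=\s\oplus\s$, where $\s^{\otimes2}\cong\Lambda(-1)[-2]$. Define
\[ \CH(\Sht^r)=\Hom\bigl(R\Gamma_c(\Sht^r,\chi^{\boxtimes r}),\ \s^{\otimes nr}\bigr) \]
in Voevodsky's category. Concretely, let $S\to\Sht^r$ be the cover obtained by extracting $f(x_i)^{1/m}$ at each leg. Then $\CH(\Sht^r)$ is an isotypic summand of $\CH^{nr/2}(S)_\Lambda$ if $nr$ is even, and a summand of $\CH^{(nr+1)/2}(S\times E_0)_\Lambda$ if $nr$ is odd. (A CM abelian variety enters \cite{Liu} in the same way.) Let $H(\Sht^r)$ be the corresponding summand of $\ell$-adic cohomology.

On the automorphic side, put $\Phi'(\E)=\Phi(\E)\otimes\omega_X(R)^{-1}$. Let $\A$ be the space of functions on the finite set of isomorphism classes of pairs $(\E,\ \E\cong\Phi'\E)$. This set is a union of adelic double cosets for inner forms of $U(n)$, with hyperspecial level over $U$. The spherical Hecke algebra of $U$ acts semisimply on $\A$. Let $\mu=\chi\cdot(-1)^{n\deg}$, a Hecke character of $K'$. For a Hecke eigensystem $\pi$, let $L(\pi\otimes\mu,s)$ be the Euler product over $U$ of the base change of $\pi$ to $K'$, twisted by $\mu$. Define Hecke operators $t_j$ by
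\[ L(\pi\otimes\mu,s)=\exp\Bigl(-\sum_{j\ge1}t_j(\pi)\frac{T^j}{j}\Bigr),\qquad T=q^{1-2s}. \]
For a polynomial $P(T)$ with $P(0)=1$, define scalars $t_j(P)$ by the same formula. Let $\A(P)\subset\A$ be the span of the eigenforms with $L$-function $P$.

The $t_j$ act on $\CH(\Sht^r)$ and $H(\Sht^r)$. So do the symmetric group $S_r$ and the partial Frobenius operators $F_1,\dots,F_r$ relative to $\F_{q^2}$, which we normalize by the factor $(-q)^{-n}$. These actions are constructed in \S\S\ref{kernels}--\ref{traces}.

\begin{defn}
Let $M^r(P)\subset\CH(\Sht^r)$ be the space of $S_r$-invariant classes on which each $t_j$ acts by $t_j(P)$ and each $F_i-1$ acts nilpotently. Define $M^r_\ell(P)\subset H(\Sht^r)$ in the same way.
\end{defn}

\begin{thm}\label{main}
Let $\rho=\ord_{T=1}P(T)$.
\begin{enumerate}
\item For $r>\rho$ we have $M^r(P)=M^r_\ell(P)=0$.
\item There is an isomorphism $M^\rho(P)\cong\A(P)$, and the cycle class map $M^\rho(P)\to M^\rho_\ell(P)$ is bijective.
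\end{enumerate}
In particular, if $\pi$ occurs in $\A$, then $L(\pi\otimes\mu,s)$ is a polynomial $P(T)$, and
\[ \ord_{s=1/2}L(\pi\otimes\mu,s)=\max\{r:M^r(P)\ne0\}. \]
\end{thm}

\subsection{Relation to the Tate conjecture}

This subsection is motivation only. Suppose $\pi$ has irreducible Langlands parameter $\sigma$, and let $V=H^1(U_k,\sigma\otimes\mu)$. The $\pi$-part of the cohomology of $\Sht^r$ is expected to be a multiple of $V^{\otimes r}$. Since $V$ sits in odd degree, the $S_r$-invariants are alternating tensors. So $\pi$ should contribute to $M^r_\ell(P)$ a multiple of $\bigwedge^rV_1$, where $V_1\subset V$ is the generalized eigenspace of normalized Frobenius with eigenvalue 1. It has dimension $\rho$.

The conjectures of Tate and Beilinson predict that $M^r(P)\to M^r_\ell(P)$ is bijective for every $r$. Theorem \ref{main} proves this for $r\ge\rho$. We prove nothing of the kind for $0<r<\rho$. In particular we do not prove the conjecture of Birch and Swinnerton-Dyer, which corresponds to $r=1$ with $\rho$ arbitrary.

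\subsection{Strategy of proof}

Let $H$ be the basic Hecke correspondence on $B$, weighted by $\chi$ and integrated over its leg. We regard it as a motive on $B\times B$. It is dualizable under convolution, and the motive of $\Sht^r$ is the $\Phi$-twisted trace of its $r$th power. This formalism is a version of the creation and annihilation operators of V.~Lafforgue \cite{La}; see also \cite{XZ,GKRV}.

The key point is that $H$ behaves like a vector space of dimension
\[ N=n(2g-2+\#R) \]
with an explicit determinant. Indeed $\bigwedge^dH$ is an integral over the \emph{linear} space $\Hom(\E,\E')$, which Poisson summation evaluates. It vanishes for $d>N$, and for $d=N$ it is the graph of $\E\mapsto\E\otimes\omega_X(R)$. This is a geometric form of the functional equation of Godement--Jacquet \cite{GJ}. It is modeled on Deligne's vanishing theorem \cite[Appendix]{Dr}; compare \cite{FGV}. (Motivic Fourier transforms were applied to cycles on shtukas, for a different purpose, by Feng--Khan \cite{FK}.) It follows that the symmetric part of $\CH(\Sht^N)$ is $\A$.

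It remains to remove $N-\rho$ legs. Because $\Phi$ involves duality, partial Frobenius acts like a bilinear form on $H$. Its alternating part is nondegenerate exactly away from the central eigenvalue, and its Pfaffian trivializes the determinant there. The argument is in the style of Kimura's finite-dimensional motives \cite{Ki}.

\begin{rmk}
Each hypothesis has one job. The constant extension makes the Hecke correspondences those of $\mathrm{GL}_n$. The ramification of $\chi$ removes singular matrices and bad fibers. The point of even degree in $\Sigma_\infty$ makes the stacks of finite type.
\end{rmk}

\subsection{Application: the Beilinson--Bloch conjecture}

Let $Y=\Sht^1$, of relative dimension $n-1$ over $U$. A power of $\Phi^2$ is a Frobenius endomorphism, so $Y$ descends to $\F_{q^2}$ with Frobenius $\Phi^2$. Define $\CH(Y_{K'})$ as above, using cycles on the generic fiber. They have codimension $\lceil n/2\rceil$. Put $\Sel=H(Y)^{F_1=1}$. Let $\m$ be the maximal ideal $(t_j-t_j(P))_{j\ge1}$ of $\Lambda[t_1,t_2,\dots]$.

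\begin{thm}\label{BB}
Assume that $\Sigma\ne R$, and that $Y$, with its leg allowed to range over $X\smallsetminus\Sigma$, is proper over $X\smallsetminus\Sigma$. Then all classes in $\CH(Y_{K'})$ are homologically trivial, and $\Sel$ is the Selmer group which receives their $\ell$-adic Abel--Jacobi map.
\begin{enumerate}
\item If $P(1)\neq0$, then $\CH(Y_{K'})_\m=\Sel_\m=0$.
\item If $P$ has a simple zero at $1$, then $\CH(Y_{K'})_\m\cong\A(P)$, and the Abel--Jacobi map $\CH(Y_{K'})_\m\to\Sel_\m$ is bijective.
\end{enumerate}
\end{thm}

The Abel--Jacobi map commutes with all Hecke operators, so it is also bijective for each eigensystem separately. Remark \ref{proper} gives examples of the properness hypothesis for every $n$. When $n$ and $\#R$ are odd, every eigenform in $\A$ has odd analytic rank.

\section{Hecke kernels}\label{kernels}

\subsection{Conventions on motives}

We use motives with coefficients in $\Lambda$ on Artin stacks, with their six operations, fundamental classes and $\ell$-adic realization \cite{CD,RS,Kh}. We write $\langle j\rangle=(j)[2j]$, and $\int$ for direct image with compact support. A local system of finite order is a motive, being a summand of the direct image from a finite \'etale cover.

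A \emph{kernel} is a motive on $B\times B$. Kernels form a monoidal category under
\[ (\mathcal K*\mathcal K')(\E,\E'')=\int_{\E'}\mathcal K(\E,\E')\otimes\mathcal K'(\E',\E''), \]
with unit $\delta=\Delta_!\Lambda$. A smooth stack over $B\times B$ with a rank one local system of finite order gives a kernel by integration. Let $Z,Z'$ be two such stacks. Suppose $C\to Z\times_{B\times B}Z'$ is proper over $Z$, and the two local systems are identified on $C$. Then a cycle of dimension $c$ on $C$ gives a morphism from the first kernel to the twist of the second by $\langle\dim Z'-c\rangle$. Such morphisms compose by refined intersection.

Let $Z_+$ classify inclusions $\E\subset\E'$ of colength one at a point $x\in U$, and let $Z_-$ classify inclusions $\E\supset\E'$. Let $H_\pm$ be the kernel of $(Z_\pm,\chi(x)^{\pm1})$. A word $w$ in the letters $\pm$ gives a stack of chains $Z_w$, smooth of relative dimension $n|w|$ over $B$, and a convolution product $H_w$. All our morphisms $H_w\to H_{w'}$ carry the twist $\langle n(|w'|-|w|)/2\rangle$, which we suppress.

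\subsection{Duality and symmetry}

\begin{lm}\label{dual}
The loci where a modification is immediately undone define morphisms $\ev_\pm\colon H_\pm*H_\mp\to\delta$ and $\coev_\pm\colon\delta\to H_\mp*H_\pm$. For either sign, they form a duality.
\end{lm}

\begin{proof}
Allow $x$ to range over $X$. The resulting stack $\overline Z_+$ is a relative Quot scheme of torsion quotients for either projection to $B$, so both projections are smooth and proper.

We claim that the preimage of $R$ is a reduced relative normal crossings divisor. This is clear outside $\Sigma$. At $v\in\Sigma$, the map $\E_v\to\E'_v$ has components $\varphi_1,\dots,\varphi_n$, one for each character of $\mu_n$. Their product is an equation for $x=v$. The relative tangent space $\Hom(\E,\E'/\E)$ surjects onto $\bigoplus_{\varphi_i=0}\Hom(\E_{v,i},\E'_{v,i})$, so the divisors $\varphi_i=0$ are smooth and transverse.

Take the $m$th root stack along each boundary component. It is still smooth and proper over both copies of $B$, and $\chi$ extends to a local system on it. At every boundary point the new stabilizer acts nontrivially on $\chi$. Hence this compactification gives the same kernel $H_+$. The morphisms are now pullback and Gysin maps for a smooth proper projection and its relative diagonal. The two duality identities hold as for the motive of a smooth projective variety: the two partial diagonals meet transversally in the identity correspondence.
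\end{proof}

Modifications at distinct points commute. Thus $Z_{\epsilon\epsilon'}$ and $Z_{\epsilon'\epsilon}$ are isomorphic where the legs are distinct. The closure of the graph gives a morphism $s\colon H_\epsilon*H_{\epsilon'}\to H_{\epsilon'}*H_\epsilon$.

\begin{lm}\label{sym}
The morphisms $s$ satisfy $s^2=1$ and the braid relations, and are natural with respect to $\ev$ and $\coev$. Moreover $\ev_-\circ s=(-1)^{n-1}\ev_+$.
\end{lm}

\begin{proof}
A composite $H_w\to H_{w'}$ of morphisms $s$ and $\ev$ matches the letters of $w$ and $w'$ in $a=(|w|+|w'|)/2$ pairs. It is given by a cycle of relative dimension $na$ over $B$. The cycle lives on the stack $C$ of pairs of chains with the same initial bundle, the same total modification, and equal matched legs.

Convolution morphisms for the affine Grassmannian are semismall \cite[Lemma 4.4]{MV}. Hence the fibers of $C\to B\times U^a$ have dimension at most $(n-1)a$. So the cycle is determined by its restriction to the locus where the $a$ legs are distinct. There the permutation relations and naturality for $\ev$ are evident. Naturality for $\coev$ follows by duality.

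The same estimate shows that $\ev_-\circ s$ is a multiple of $\ev_+$. To find the multiple, fix the initial bundle. Let $h$ be the first Chern class of the length one quotient at the $+$ leg. The cohomology of either chain space is lisse over $U^2$, so $s$ preserves $h^{n-1}$ on every fiber. Over a point of the diagonal, $\ev_\pm$ is integration over a $\mathbf P^{n-1}$ on which this quotient is $\mathcal O(\mp1)$. The ratio is $(-1)^{n-1}$.
\end{proof}

We take $c=-s$ as the symmetry on pairs of letters. We then have a monoidal functor to kernels from the free rigid symmetric monoidal category on one object $H$. It sends $H$ to $H_+$ and $H^\vee$ to $H_-$. The two evaluation maps go to $\ev_+$ and $\ev_+\circ c=(-1)^n\ev_-$.

\section{Stacks of shtukas as traces}\label{traces}

\subsection{Partial Frobenius as a bilinear form}

For a kernel $\mathcal K$ put $\Tr\mathcal K=\int_\E\mathcal K(\E,\Phi\E)$. Let $\Sht^w$ be the stack of chains of type $w$ from $\E$ to $\Phi\E$. By base change, $\Tr H_w$ is its compactly supported motive with coefficients in $\boxtimes\chi^{\pm1}$.

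\begin{lm}\label{finite}
The stack $\Sht^w$ is a smooth Deligne--Mumford stack of finite type and dimension $n|w|$. The same holds with $\Phi'$ in place of $\Phi$.
\end{lm}

\begin{proof}
All but finiteness follows as usual from $d\Phi=0$. We have $\Phi^2\E=\Fr^{2*}\E\otimes\mathcal M$ for a line bundle $\mathcal M$ of degree zero on $\mathcal X$. A chain and its image under $\Phi$ give a rational isomorphism $\tau\colon\E\dashrightarrow\Phi^2\E$. It has at most $2|w|$ poles and is an isomorphism near $R$.

Suppose two consecutive Harder--Narasimhan slopes of $\E$ differ by more than $2|w|$. Then $\tau$ preserves the corresponding subbundle. Let $v\in\Sigma_\infty$ have even degree. The characters of $\mu_n$ in the fiber of this subbundle at $v$ form a nonempty proper subset of $\mathbf Z/n$. The characters of $\mathcal M$ along the $\Fr^2$-orbit of $v$ add up to $\pm1$. Following $\tau$ around the orbit shows that the subset is stable under translation by 1, which is absurd. So the instability of $\E$ is bounded. Its degree is determined by $w$.
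\end{proof}

The morphism $\Phi$ exchanges upper and lower modifications. It therefore induces a universal homeomorphism from $Z_\mp$ to the pullback of $Z_\pm$ by $\Phi\times\Phi$. Together with the Frobenius of the cover $y^m=f$, this gives isomorphisms $\Phi^*H_\pm\to H_\mp$. They commute with $s$, as one checks at distinct legs. They multiply $\ev$ by $q^n$, the degree of Frobenius in relative dimension $n$.

Multiply both isomorphisms by a square root of $(-q)^{-n}$. By Lemma \ref{sym}, they now carry each of $\ev_+$ and $\ev_+\circ c$ to the other. Write $\bar v$ for the word $v$ with its signs reversed. We have obtained monoidal isomorphisms $\Phi^*H_v\cong H_{\bar v}$ which respect symmetry and duality.

Pullback by $\Phi$ is an equivalence on motives and is compatible with $\int$. So we may substitute $\E_2=\Phi\E$ in $\int H_w(\E_1,\E_2)\otimes H_v(\E_2,\Phi\E_1)$. This gives an isomorphism
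\begin{equation}\label{rot}
\Tr H_{wv}\longrightarrow\Tr H_{\bar vw},
\end{equation}
natural in $v$ and $w$ and multiplicative in $v$. It is the normalized pullback by partial Frobenius.

Let $\mathcal D$ be the free $\Lambda$-linear rigid symmetric monoidal category on an object $H$ with an isomorphism $\beta\colon H\to H^\vee$. Put
\[ F=(\beta^\vee)^{-1}\beta\in\End H,\qquad t_j=\tr(F^j)=\tr(F^{-j}). \]
Its morphisms are linear combinations of string diagrams with beads. A bead on $H$ denotes $\beta$, and a bead on $H^\vee$ denotes $(\beta^\vee)^{-1}$. Thus $\End\mathbf 1=\Lambda[t_0,t_1,\dots]$ and $\End H=\Lambda[t_0,t_1,\dots][F^{\pm1}]$.

\begin{prop}\label{functor}
The assignment $w\mapsto\Tr H_w$ extends to a linear functor on $\mathcal D$.
\end{prop}

\begin{proof}
To apply a bead to a letter, move the letter to the right end using $c$, apply \eqref{rot}, and move it back to its position. Naturality in $w$ shows that beads slide through crossings and commute with morphisms on the other letters. Multiplicativity, together with naturality in $v$ for $c$, shows that beads on different letters commute. Naturality in $v$ for evaluation and coevaluation shows that a bead on each end of a cap or cup cancels. These are the defining relations of $\mathcal D$ over the category without beads.
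\end{proof}

We do not claim that this functor is monoidal. It supplies the operators of the introduction: $S_r$ acts through $s$, and $F_i$ is $F$ on the $i$th letter. For one leg, $F=(-q)^{-n}(\Phi^2)^*$. It remains to justify the notation $t_j$.

\subsection{Closed loops are Hecke operators}

The following is a form of the identity ``$S=T$'' of \cite{La,XZ}. We normalize the Satake isomorphism so that the letter $+$ corresponds to the standard representation.

\begin{prop}\label{ST}
Let $j\ge1$. Where the legs avoid $X(\F_{q^{2j}})$, the element $t_j\in\End\mathbf 1$ acts on $\Sht^w$ by the Hecke correspondence $t_j$ of the introduction. The same holds for $\Phi'$.
\end{prop}

\begin{proof}
Let $u=(+-)^j$, and let $\sigma\colon H_{\bar u}\to H_u$ be the cyclic permutation formed with $s$. The loop $t_j$ is obtained by creating $u^\vee u$, passing $u$ once around by \eqref{rot}, moving it across $w$, applying $-\sigma$, and annihilating. The minus sign is the sign of a $2j$-cycle. Any signs in the dualities cancel between creation and annihilation. Hence $t_j$ is $-(-q)^{-nj}$ times the refined intersection of the cycle $\sigma$ with the graph of $\Phi$, on the compactified space of chains of type $u$.

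A point of this intersection is a $\Phi$-equivariant modification of the shtuka. Its legs are $x,\Fr x,\dots,\Fr^{2j-1}x$ for some $x\in X(\F_{q^{2j}})$. Over our locus, bounded modifications of this kind form finite \'etale Hecke correspondences. So $t_j$ is a linear combination of them, and we need only find the coefficients.

These can be computed $\ell$-adically over a geometric point of $\Sht^w$. They depend only on the completion of the shtuka at the legs of $u$, which Lang's theorem identifies with a fixed model. We use the Lefschetz--Verdier formula for a correspondence composed with Frobenius: after proper direct image, the local term at a rational point is the trace on the stalk \cite{Va}, \cite[Proposition A.12]{YZ1}. Apply it to the map sending a chain to its legs and total modification. The coefficient of a modification is the trace of $\sigma\circ\Fr$ on the stalk of the direct image of $\boxtimes\chi^{\pm1}$. For $x\in R$ this stalk vanishes. For $x\in U$ we get $\chi(x)h_x$, where $h_x$ is the trace function of a convolution of $2j$ minuscule Satake sheaves.

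For an unramified group, the trace function of the Satake sheaf of a representation has as Satake transform the character of that representation on the Frobenius coset \cite[\S3.5]{XZ}. Our representation is $(\mathrm{std}\otimes\mathrm{std}^\vee)^{\otimes j}$. Since $s$ is defined by fusion, $\sigma\circ\Fr$ permutes its factors cyclically, up to a scalar. Therefore $h_x(\pi)$ is a constant multiple of $\tr(s_x)$, where $s_x\in\mathrm{GL}_n(\Lambda)$ is the unitary Satake parameter at $x$ of the base change of $\pi$ to $K\F_{q^{2j}}$.

We find the constant from the trivial representation. There $h_x$ acts by the trace of $\sigma\circ\Fr$ on the cohomology $H^*(\mathbf P^{n-1})^{\otimes2j}$ of the whole chain space. This trace is $\#\mathbf P^{n-1}(\F_{q^{2j}})$, so $h_x(\pi)=q^{j(n-1)}\tr(s_x)$. The loop therefore has Satake transform
\[ -(-q)^{-nj}q^{j(n-1)}\sum_{x\in U(\F_{q^{2j}})}\chi(x)\tr(s_x)
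=-q^{-j}\sum_{x\in U(\F_{q^{2j}})}\mu(x)\tr(s_x). \]
This is $t_j(\pi)$, by the logarithm of the Euler product.
\end{proof}

\section{The functional equation}

The goal of this section is the following theorem. Let $\Theta_d$ be the kernel attached to $\bigwedge^dH$.

\begin{thm}\label{FE}
We have $\Theta_d=0$ for $d>N$, and $t_0$ acts as $N$. There is an isomorphism of motives
\[ \Tr\Theta_N\cong\A^\vee\otimes\s^{\otimes nN} \]
which commutes with every $t_j$, $j\geq 1$.
\end{thm}

\subsection{Poisson summation}

Let $Q_d$ classify maps $\varphi\colon\E\to\E'$ which are invertible along $R$, with $\deg\E'-\deg\E=d$. It is smooth. The map to $Q_d$ from chains of type $+\dots+$ is proper and generically an $S_d$-cover. By the dimension estimate of Lemma \ref{sym}, pushforward followed by pullback is the sum of all permutations formed with $s$. The other composite is $d!$. As $c=-s$, we conclude that
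\begin{equation}\label{theta}
\Theta_d(\E,\E')=\int_\varphi\chi^{(d)}(\operatorname{div}\det\varphi),
\end{equation}
where $\chi^{(d)}$ is the local system on $\operatorname{Sym}^dU$ induced by $\chi$.

Regard $R$ as a reduced divisor on $\mathcal X$, so that $\omega_{\mathcal X}(R)$ is the pullback of $\omega_X(R)$. Put $\mathcal H=\mathcal Hom(\E,\E')$ and $W=H^0(\mathcal H|_R)$. The space $W$ has one $n\times n$ block for each point of $R\smallsetminus\Sigma$, and $n$ blocks of size one for each point of $\Sigma$.

By geometric class field theory, the $\chi^{(d)}$ come from a multiplicative local system $\chi_J$ on the group of line bundles on $X$ trivialized along $R$. Define a motive on $W$ by
\[ \G(w)=\chi_J(\det\E'\otimes\det\E^{-1},\ \det w) \]
on invertible $w$, extended by zero. Then \eqref{theta} is the integral of $\G(\varphi|_R)$ over all $\varphi\in H^0(\mathcal H)$.

Fix a nontrivial Artin--Schreier local system $\psi$, and put $\widehat\G(p)=\int_w\G(w)\psi(\tr pw)$. The usual proof of Fourier inversion \cite[\S1.2]{Lm} uses only base change and $\int_{\mathbf A^1}\psi=0$, so it applies to motives.

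\begin{lm}\label{gauss}
The motive $\widehat\G$ vanishes on noninvertible $p$. On invertible $p$ it is $\G(p^{-1})\otimes\s^{\otimes\dim W}$.
\end{lm}

\begin{proof}
The motive $\G$ transforms under $\operatorname{Aut}(\E|_R)$ by a character. On each block at $v$, this character is $\chi_v\circ\det$ for a nontrivial Kummer local system $\chi_v$. A noninvertible $p$ is fixed by a subgroup conjugate to $\operatorname{diag}(\mathbf G_m,1,\dots,1)$ in some block. The character is nontrivial on this subgroup, so $\widehat\G(p)=0$.

For invertible $p$, substitute $w=p^{-1}z$. We get $\G(p^{-1})$ times a product of integrals $\int_{\mathrm{GL}_b}\chi_v(\det z)\psi(\tr z)$. Integrate first along the orbits of the upper unipotent group acting on the left. The function $\tr z$ is affine on each orbit, and is constant only if $z$ is upper triangular. So the integral is $g_v^{\otimes b}\langle-b(b-1)/2\rangle$, where $g_v=\int_{\mathbf G_m}\chi_v\psi$.

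Since $m\mid q+1$, the motive $g_v$ is a rank one summand of $h^1$ of the curve $x^q+x=y^{q+1}$. The Jacobian of this curve is isogenous to a power of $E_0$. Hence $g_v\cong\s$, and the block contributes $\s^{\otimes b^2}$. A change of trivialization of $\E|_R$ acts on this invertible motive through a connected group, hence trivially. So the calculation holds in families.
\end{proof}

Let $\Gamma$ be the kernel of the graph of $\E\mapsto\E\otimes\omega_X(R)$.

\begin{lm}\label{poisson}
We have $\Theta_d=0$ for $d>N$. Over any quasi-compact open subset of $B\times B$, we have $\Theta_N\cong\Gamma\otimes\s^{\otimes nN}$.
\end{lm}

\begin{proof}
Over the given open set, choose $a$ with $H^1(\mathcal H(aR))=0$. Consider the map of vector bundles
\[ V=H^0(\mathcal H(aR))\longrightarrow W'=H^0(\mathcal H(aR)/\mathcal H(-R)). \]
Extend $\G$ by zero from $W$ to $W'$. Then $\Theta_d=\int_V\G$, and Fourier inversion on $W'$ gives
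\begin{equation}\label{pois}
\Theta_d\cong\int_{p\in W'^\vee}\widehat\G(p|_W)\int_{\varphi\in V}\psi(-p(\varphi))\,\langle\dim W'\rangle
\cong\int_{p\perp V}\widehat\G(p|_W)\,\langle\dim W'-\dim V\rangle.
\end{equation}
The cokernel of $V\to W'$ is $H^1(\mathcal H(-R))$. By Serre duality, a functional $p\perp V$ is a map $p\colon\E'\to\E\otimes\omega_X(R)$, and $p|_W$ is its residue.

By Lemma \ref{gauss}, only maps invertible along $R$ contribute. Such a map is injective of colength $N-d$. There are none if $d>N$. If $d=N$ they are isomorphisms, so their moduli stack is the graph defining $\Gamma$. There $\G(p^{-1})$ is the fiber of $\chi_J$ at the fixed point $(\omega_X(R)^{\otimes n},\mathrm{res})$, so it is constant.

It remains to count factors of $\s$. Write $e$ for the coherent Euler characteristic. Their number is
\[ \dim W+2e(\mathcal H(-R))=e(\mathcal H)+e(\mathcal H(-R))=e(\mathcal End\,\E\otimes\omega_X(R))-e(\mathcal End\,\E)=nN.\qedhere \]
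\end{proof}

\subsection{Compatibility with Hecke operators}

Twisting by a line bundle commutes with modifications, so there is an obvious isomorphism $\Gamma*H_\pm\cong H_\pm*\Gamma$.

\begin{lm}\label{cross}
Under the isomorphism of Lemma \ref{poisson}, the symmetry $\Theta_N*H_+\to H_+*\Theta_N$ is the obvious isomorphism, multiplied by a scalar depending only on the degree of the bundles.
\end{lm}

\begin{proof}
Work over the stack of triples $(\E,\E'',x)$ with $\deg\E''-\deg\E=N+1$ and $x\in U$. Form $V$, $W'$ and $\G$ for the pair $(\E,\E'')$. The hypersurface of singular matrices in $\Hom(\E_x,\E''_x)$ has two resolutions. One chooses a hyperplane containing the image, and the other a line in the kernel. Let $D_1,D_2$ be the direct images of $\Lambda$ from them.

These choices amount to factoring $\varphi\colon\E\to\E''$ through a lower modification of $\E''$, or through an upper modification of $\E$. So before integration over $x$, the two convolutions are
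\[ \int_{\varphi\in V}\G(\varphi)\otimes D_i(\varphi_x),\qquad i=1,2. \]
The fiber product of the resolutions gives a morphism $D_1\to D_2$. Up to sign it induces the symmetry, since the two agree where the legs are distinct (proof of Lemma \ref{sym}).

Apply Fourier inversion as in \eqref{pois}. The integrals become twists of $\int_p\widehat\G(p|_W)\otimes I_i(p)$, where
\[ I_i(p)=\int_{\varphi\in V}\psi(-p(\varphi))\,D_i(\varphi_x). \]
The symmetry is induced by a morphism $I_1\to I_2$. We may restrict to $p$ with $p|_W$ invertible. Compute $I_i$ by first fixing the hyperplane or the line. This is precisely the second step of \eqref{pois} for the factor $\Theta_N$. It shows that both $I_i$ are the same twist of the constant motive on the same closed substack. That substack classifies maps $p\colon\E''\to\E\otimes\omega_X(R+x)$ which identify $\E''$ with an upper modification of $\E\otimes\omega_X(R)$ at $x$. It is a copy of $Z_+$, whose components are indexed by the degree. An endomorphism of the constant motive on a smooth connected stack is a scalar.
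\end{proof}

\begin{proof}[Proof of Theorem \ref{FE}]
The vanishing is in Lemma \ref{poisson}. The loop $t_0$ is given by a cycle of codimension zero on the diagonal $B$, so it is a locally constant scalar. Closing one strand of the antisymmetrizer on $N+1$ letters gives $(t_0-N)/(N+1)$ times the antisymmetrizer on $N$ letters. Now $\Theta_{N+1}=0$, while $\Theta_N\ne0$ over each component of $B$. Hence $t_0=N$.

The $\Phi$-trace of $\mathcal K*\Gamma$ is the $\Phi'$-trace of $\mathcal K$. In particular $\Tr\Gamma=\A^\vee$. By Lemma \ref{finite}, a calculation with finitely many traces involves only a quasi-compact part of $B\times B$. So Lemma \ref{poisson} gives an isomorphism $\Tr\Theta_N\cong\A^\vee\otimes\s^{\otimes nN}$, and we may use it to compute $t_1,\dots,t_J$ for any given $J$.

In the loop $t_j$, the word $(-+)^j$ crosses $\Theta_N$. By Lemma \ref{cross}, a $+$ step between two given degrees contributes a scalar. By duality, a $-$ step between the same degrees contributes its inverse. The scalars cancel, so $t_j$ is the loop for $\Phi'$ acting on the empty word. By Proposition \ref{ST} it is the Hecke operator $t_j$ on $\A$.

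Finally, since $\Theta_d=0$ for $d>N$, Newton's identities express each $t_j$ on $\Tr\Theta_N$ as a universal polynomial in $t_1,\dots,t_N$. As $J$ was arbitrary, the same identities hold on $\A$. So the isomorphism chosen for $J=N$ commutes with every $t_j$.
\end{proof}

The last paragraph also shows that the $L$-function of an eigenform in $\A$ is a polynomial.

\section{Proof of the main theorem}

Divide $\mathcal D$ by the tensor ideal generated by the antisymmetrizer on $H^{\otimes(N+1)}$, by $t_0-N$, and by all $t_j-t_j(P)$. Let $\mathcal C$ be the additive idempotent completion of the quotient. By Proposition \ref{functor} and Theorem \ref{FE},
\[ A(w)=\{z\in\Hom(\Tr H_w,\s^{\otimes n|w|}):t_jz=t_j(P)z\text{ for all }j\ge1\} \]
is a contravariant linear functor on $\mathcal C$. So is its $\ell$-adic analogue $A_\ell$, and the cycle class is a natural transformation $A\to A_\ell$. Theorem \ref{FE} says that
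\begin{equation}\label{top}
A({\textstyle\bigwedge^N}H)=A_\ell({\textstyle\bigwedge^N}H)\cong\A(P).
\end{equation}
If $\mathcal C=0$, every space in Theorem \ref{main} vanishes. So assume $\mathcal C\ne0$; then $\End\mathbf 1=\Lambda$.

\begin{prop}\label{linear}
In $\mathcal C$ there is a decomposition $H=H_1\oplus H'$, with $F-1$ nilpotent on $H_1$ and invertible on $H'$. We have $\rho\equiv N\pmod 2$, and
\[ {\textstyle\bigwedge^{\rho+1}}H_1=0,\qquad{\textstyle\bigwedge^\rho}H_1\cong{\textstyle\bigwedge^N}H. \]
\end{prop}

\begin{proof}
Newton's identities give $\sum_d(-T)^d\tr(\bigwedge^dF)=P(T)$. Insert $F$ on $N$ strands of the antisymmetrizer on $N+1$ letters, and close those strands. The result is the Cayley--Hamilton identity $F^NP(F^{-1})=0$. This yields the decomposition, with projectors that are polynomials in $F$. For any polynomial $b$, the trace of $b(F)$ is the sum of the values of $b$ at the $N$ roots of $T^NP(T^{-1})$. Hence $\dim H_1=\rho$ and $\dim H'=N-\rho$. Put $d=(N-\rho)/2$.

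We have $F^\vee\beta F=\beta$, so $H_1$ and $H'$ are orthogonal for $\beta$. The alternating form
\[ \beta-\beta^\vee=\beta^\vee(F-1) \]
is therefore nondegenerate on $H'$. Consider wedge product with the inverse form, and contraction with the form. As for a symplectic vector space, they define an action of $\mathfrak{sl}_2$ on $\bigoplus_i\bigwedge^iH'$, in which $\bigwedge^iH'$ has weight $i-d$.

The sum is finite, since $H'$ is a summand of $H$. So applying $\Hom(Z,-)$, for any object $Z$, gives a locally finite representation of $\mathfrak{sl}_2$. Its weights are integers, and the $i$th power of the raising operator identifies weights $-i$ and $i$. By Yoneda's lemma, $d$ is an integer, $\bigwedge^{2d}H'\cong\mathbf 1$, and $\bigwedge^iH'=0$ for $i>2d$.

Now $\bigwedge^{\rho+1}H_1\cong\bigwedge^{\rho+1}H_1\otimes\bigwedge^{2d}H'$ is a summand of $\bigwedge^{N+1}H=0$. Consequently the only surviving term in $\bigwedge^N(H_1\oplus H')$ is $\bigwedge^\rho H_1\otimes\bigwedge^{2d}H'\cong\bigwedge^\rho H_1$.
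\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $c=-s$, we have $M^r(P)=A(\bigwedge^rH_1)$ and $M^r_\ell(P)=A_\ell(\bigwedge^rH_1)$. The theorem follows from Proposition \ref{linear} and \eqref{top}.
\end{proof}

\section{Cycles on the generic fiber}

To pass to the generic fiber, we first replace eigenspaces with localizations. Frobenius acts on $\s$ by $-q$. Hence $C=\CH(Y)^{F=1}$ is the group of classes defined over $\F_{q^2}$.

\begin{lm}\label{local}
If $\rho\le1$, then $C_\m=M^1(P)$ and $\Sel_\m=M^1_\ell(P)$.
\end{lm}

\begin{proof}
An element $b(t,F)\in\End_{\mathcal D}H$ acts on $C$ as $b(t,1)$. If it vanishes in $\mathcal C$, it acts as an element of $\m$, because the other generators of the ideal act as zero. If $\mathcal C=0$, apply this to $1$. If $\rho=0$, apply it to $F^NP(F^{-1})$. In both cases $C_\m=0$.

Suppose $\rho=1$. By Proposition \ref{linear}, the projector onto $H_1$ factors as
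\[ H\to H_1\cong{\textstyle\bigwedge^N}H\cong H_1\to H. \]
Lift the two halves to $\mathcal D$. They induce Hecke-equivariant maps $\CH(Y)\to\A\to\CH(Y)$. The composite acts on $C$ as an element of $1+\m$, and the second map carries $\A(P)$ into $M^1(P)$. Some element of $1+\m$ projects $\A$ onto $\A(P)$. So an element of $1+\m$ carries $C$ into its submodule $M^1(P)$, which is killed by $\m$. This proves the first claim. The same argument applies in cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BB}]
Let $\lambda\colon Y\to U$ be the leg map. By hypothesis it extends to a smooth proper map over a point of $R\smallsetminus\Sigma$. Inertia at that point acts on $R^i\lambda_*\Lambda\otimes\chi^{-1}$ by a nontrivial scalar, so this sheaf has no global sections. Thus all classes on the generic fiber are homologically trivial. As $U$ is affine, the Leray spectral sequence gives, up to twist,
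\[ H(Y)=H^1(U_k,R^{n-1}\lambda_*\Lambda\otimes\chi^{-1}). \]
Its Frobenius invariants form the Selmer group, and the cycle class on $Y$ induces the Abel--Jacobi map.

The restriction $C\to\CH(Y_{K'})$ is surjective, and is Hecke-equivariant by Proposition \ref{ST}. Its kernel is spanned by cycles in closed fibers. The class of such a cycle lies in the second step of the Leray filtration, which is zero. The cycle class therefore factors as
\[ C_\m\twoheadrightarrow\CH(Y_{K'})_\m\longrightarrow\Sel_\m. \]
By Lemma \ref{local} and Theorem \ref{main}, the composite is bijective. Its source is $0$ if $\rho=0$ and $\A(P)$ if $\rho=1$. Hence both maps are bijective.
\end{proof}

\begin{rmk}\label{proper}
Suppose $\Sigma$ consists of two closed points of even degree, each meeting $\Sigma_\infty$. For a point of $Y$, the chain $\E\subset\Phi\E\supset\Phi^2\E$ is a shtuka with one zero and one pole. It belongs to a division algebra over $K'$ with invariants $\frac1n,-\frac1n,\frac1n,-\frac1n$. Lau's criterion \cite{Lau} says that the stack of such shtukas of fixed degree is proper away from the ramified places if the fractional parts satisfy $\sum_v\{i\operatorname{inv}_v\}>1$ for $0<i<n$. Here the sum is $2$. The stack $Y$ is finite over this stack, since it is cut out by identifying the image under $\Phi$ with the image under partial Frobenius. So the properness hypothesis of Theorem \ref{BB} holds.
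\end{rmk}

\end{document}
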